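# On Non-Trivial Zero Knowledge with Many Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A zero-knowledge protocol is non-trivial if its completeness, soundness and zero-knowledge errors sum to noticeably less than one. Such protocols for NP are known to imply one-way functions, under worst-case hardness, when they have constantly many rounds and public coins. Here both restrictions are removed, for every inverse-polynomial gap, when hardness and security are measured against quasi-polynomial circuits. The main tool is a planning algorithm for games against chance. It runs in time $n^{O(\log^2 n)}$ and matches every strategy outside a set of rare outcomes, which it can recognize. A lower bound of $n^{\Omega(\log\log n)}$ shows that this planning task has no polynomial solution.

## 1. Introduction

The study of the assumptions needed for zero knowledge goes back to Ostrovsky and Wigderson [18]. Consider a protocol with completeness error $\varepsilon_c$, soundness error $\varepsilon_s$ and zero-knowledge error $\varepsilon_z$. Errors that sum to one can be achieved for all of NP by choosing at random whether to reject, to accept, or to ask for the witness. The protocol is called *non-trivial* if, on inputs of length $n$,

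$$\varepsilon_c+\varepsilon_s+\varepsilon_z\le 1-\gamma,\qquad \gamma=1/\mathrm{poly}(n).\tag{1}$$

Chakraborty, Hulett, Khurana and Tomer [3] ask whether non-trivial zero knowledge implies one-way functions.

For negligible errors, Hirahara and Nanashima [12] derive one-way functions from zero knowledge for NP and the worst-case hardness of NP; see also [14]. Chatterjee, Li and Vasudevan [4] treat $k$-round public-coin protocols with $\varepsilon_c+\varepsilon_s+(2k-1)\varepsilon_z<1$.

The closest work to ours is [3], which covers the whole range (1) for a constant number of rounds. It obtains one-way functions for public coins, and auxiliary-input one-way functions for private coins. Its cheating prover picks the best of many simulated messages, and its distinguisher flags messages that are too good. Every round adds a level of recursion, so the attack takes time $n^{O(k)}$.

We keep the pairing of a prover with a distinguisher, but use a recursion of depth $O(\log^2 n)$ for any polynomial number of rounds. Several ingredients are borrowed. The inner iteration is the reward-weighted update of Dayan and Hinton [5], whose convergence is studied in [20]. It is related to the recursive biased-continuation attack of Berman, Haitner and Tentes [1]. Bounding a control problem by a martingale is the method of [19, 2], and Goldberg and Chen [8] build such bounds by nested simulation. Changing the reward by a potential is familiar from [17]. Our step is to combine these so that $O(\log n)$ updates shrink the error by a constant factor, however small it already is.

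Section 2 fixes the setting, Section 3 develops the planning algorithm, and Section 4 applies it to zero knowledge. All proofs are in Appendix A.

### 1.1 Contributions

- If NP is hard in the worst case for quasi-polynomial circuits, then NP has non-trivial zero-knowledge arguments if and only if one-way functions exist, both with quasi-polynomial security (Theorem 2). The number of rounds is any polynomial, the coins may be private, and the honest prover need not be efficient.
- Suppose a proof system for a quasi-polynomially hard language has an efficient prover and is zero knowledge only against polynomial-size distinguishers. Then (1) still gives auxiliary-input one-way functions (Theorem 3).
- We solve the underlying planning problem in time $n^{O(\log^2 n)}$ (Theorem 1) and show that it needs $n^{\Omega(\log\log n)}$ queries (Proposition 1).

Our hardness and security assumptions are stronger than the polynomial ones in [3]. Under our assumptions, the attack of [3] reaches only polylogarithmically many rounds. The question under purely polynomial assumptions is not settled here.

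### 1.2 Motivational example

Suppose the prover sends one bit, and the verifier then accepts with probability $1/2$ or $1/2+\gamma$, depending on the bit. Start from the uniform strategy and repeatedly reweight each action by its acceptance probability. One update multiplies the odds of the better action by $1+2\gamma$, so about $1/\gamma$ updates are needed. In a long protocol each update calls the previous strategy many times, which makes the cost exponential in $1/\gamma$.

Now suppose we hold an upper bound on the value of every position that is accurate to order $\gamma$. We can charge each action the drop it causes in this bound, and divide the charges by $\gamma$. The actions then differ by a constant, and reweighting is fast again. We will show that reweighting also produces a more accurate upper bound, so the procedure can be repeated.

## 2. Framework

### 2.1 Protocols

*Quasi-polynomial* means $2^{(\log n)^{O(1)}}$. A language is *hard* if no family of quasi-polynomial circuits decides it on infinitely many input lengths. A polynomial-time function is *one-way* if no such family inverts it with inverse quasi-polynomial probability on infinitely many lengths.

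The verifier runs in polynomial time and uses private coins $\omega\in\{0,1\}^\kappa$. After padding, each position of the transcript $\tau$ belongs to a fixed party. The *view* is $w=(\tau,\omega)\in\{0,1\}^r$, with the coins written last. The simulator $S$ runs in polynomial time and outputs $r$ bits on every input.

A *non-trivial argument* for $L$ satisfies (1) and the following conditions.

1. For $x\in L$, the honest prover is accepted with probability at least $1-\varepsilon_c$.
2. For every quasi-polynomial prover family and all long enough $x\notin L$, the acceptance probability is at most $\varepsilon_s$.
3. For every quasi-polynomial distinguisher family and all long enough $x\in L$, the advantage in telling the honest view from $S(x)$ is at most $\varepsilon_z$.

Negligible terms can be absorbed into the errors. We write $TV(P,Q)=\sup_A|P(A)-Q(A)|$, and we ignore the exponentially small error of tossing a coin with rational bias.

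### 2.2 Trees and policies

Consider the complete binary tree of depth $r$. Each internal level consists either of *decision* nodes or of *chance* nodes. We write $s\preceq u$ if $s$ is a prefix of $u$.

A *model* $Q$ gives positive transition probabilities $Q(c\mid u)$ from each internal node $u$ to its children $c$. We also write $Q$ for the resulting law on the leaves. A *policy* $\pi$ chooses the child at decision nodes, possibly using private coins and memory. Chance nodes always follow $Q$. The expectation over the final leaf, starting from $s$, is $\mathbb E_\pi[\,\cdot\mid s]$.

A function $U\ge0$ on the nodes is a *supersolution* if

$$U(u)\ge\max_c U(c)\ \text{ at decision nodes},\qquad U(u)\ge\sum_cQ(c\mid u)U(c)\ \text{ at chance nodes}.$$

It then satisfies $\mathbb E_\pi[U(w)\mid s]\le U(s)$ for every policy. A function is *neutral* if it is constant along edges leaving decision nodes, and equals the $Q$-average over the children at chance nodes. A neutral function is a martingale under every policy.

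## 3. Planning by reweighting

Let $g$ be a reward on the leaves with values in $[0,1]$, and let $\varepsilon\in(0,1/2)$. Set

$$J=\lceil\log_{4/3}(1/\varepsilon)\rceil,\quad D=\lceil Jr/\varepsilon\rceil,\quad T=\lceil20\ln D\rceil,\quad \xi=\frac1{50r},\quad m=\Big\lceil\xi^{-2}\ln\frac{2JT4^{r+1}}{\varepsilon}\Big\rceil.$$

### 3.1 Constant accuracy

The first procedure works in the subtree below a node $s$, with an auxiliary reward $f$ taking values in $[1,2]$.

> **Algorithm 1: Reweight$(s,f)$**
>
> 1. Set $\pi_0=Q$. For $j=0,\dots,T-1$:
>    - For each $u\succeq s$, let $v_j(u)$ be the average of $f$ over $m$ fresh runs of $\pi_j$ from $u$.
>    - Put $\bar v_j(u)=\sum_c\pi_j(c\mid u)v_j(c)$, where $\pi_j=Q$ at chance nodes.
>    - At decision nodes put $\pi_{j+1}(c\mid u)=\pi_j(c\mid u)\,v_j(c)/\bar v_j(u)$.
> 2. Let $\rho=\max_{j<T}v_j(s)$, and let $\pi^*$ be the policy $\pi_j$ with the first maximizing index.
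> 3. Let $K_j(v)$ be the product of $v_j(c)/\bar v_j(u)$ over the chance edges $(u,c)$ between $s$ and $v$. Put $H=\frac{11\rho}{10T}\sum_{j<T}K_j$.
> 4. Let $R(v)$ be the product of $\pi_T(c\mid u)/Q(c\mid u)$ over the decision edges between $s$ and $v$. Call $v$ *regular* if $R\le D$ on the whole path from $s$ to $v$.

A run is *accurate* if $|v_j(u)-\mathbb E_{\pi_j}[f\mid u]|\le\xi$ for all $j$ and $u$.

**Lemma 1.** *In an accurate run the following hold.*

*(a) $H$ is neutral, $H(s)=11\rho/10$, and $H\ge f$ at regular leaves.*

*(b) $\mathbb E_{\pi^*}[f\mid s]\ge\rho-\xi$.*

*(c) Under $Q$, a path from $s$ ends in an irregular leaf with probability at most $1/D$. Both children of a regular chance node are regular, and a regular decision node has a regular child.*

Thus one computation gives both a policy and an upper bound that is valid outside a rare set.

### 3.2 Shrinking the error

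Consider a supersolution $U$ together with one policy $\sigma_s$ for each node $s$. Call this pair *$\theta$-good* if $U\le g$ on the leaves and

$$\mathbb E_{\sigma_s}[g\mid s]\ge U(s)-\theta\qquad\text{for every node } s.\tag{2}$$

The *slack* of an edge $(u,c)$ is $U(u)-U(c)$ at a decision node. At a chance node it is $U(u)-\sum_{c'}Q(c'\mid u)U(c')$, the same for both children. Let $A_s(v)$ be the total slack between $s$ and $v$. Then $A_s$ is nondecreasing along paths, and $U+A_s$ is neutral.

> **Algorithm 2: Refine$(U,\sigma,\theta)$**
>
> 1. For each node $s$, run Reweight$(s,f_s)$ with $f_s(w)=2-\min\{A_s(w)/\theta,1\}$. Call its outputs $\rho_s$, $\pi^*_s$ and $H_s$.
> 2. For $v\succeq s$, put $U_s(v)=U(v)+A_s(v)-\theta(2-H_s(v))$ if $v$ is regular in this run, and $U_s(v)=0$ otherwise.
> 3. Put $U'(v)=\min\{U(v),\ \min_{s\preceq v}U_s(v)\}$.
> 4. If $\rho_s\le3/2$, put $\sigma'_s=\sigma_s$. Otherwise $\sigma'_s$ follows $\pi_s^*$ until, at some node $u$, the next move would give $A_s\ge\theta$. At that point it does not make the move, and switches to $\sigma_u$.

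Step 4 needs no knowledge of the future. At a decision node the proposed move is the policy's own, and at a chance node both children have the same value of $A_s$.

**Lemma 2.** *If $(U,\sigma)$ is $\theta$-good and all runs are accurate, then $(U',\sigma')$ is $\frac34\theta$-good. Moreover, $Q\{w:U'(w)\ne U(w)\}\le r/D$.*

The algorithms are written for all nodes at once, but we evaluate them only where needed.

**Theorem 1.** *Let $r,1/\varepsilon\le n$, and suppose that $Q$ and $g$ are given by oracles returning $n$-bit rationals. There is a randomized construction of a policy $\hat\pi$ and a set $E$ of leaves such that, with probability at least $1-\varepsilon$,*

$$Q(E)\le\varepsilon\qquad\text{and}\qquad\sup_\pi\mathbb E_\pi\big[g\,\mathbb I\{w\notin E\}\big]\le\mathbb E_{\hat\pi}[g]+\varepsilon.\tag{3}$$

*Playing $\hat\pi$ and deciding membership in $E$ each take time $n^{O(\log^2n)}$.*

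In particular, $\hat\pi$ comes within $(C+1)\varepsilon$ of every policy whose leaf law is at most $C\cdot Q$.

### 3.3 A lower bound

The running time cannot be made polynomial. We adapt the hidden-fault trees of Zhan, Kimmel and Hassidim [22], and analyze them by a conflict argument in the style of [7].

**Proposition 1.** *For infinitely many $n$, any algorithm with the guarantee of Theorem 1 needs $n^{\Omega(\log\log n)}$ reward queries to make its first move. This holds even when $Q$ is uniform.*

## 4. Application

### 4.1 A prover and a test

Regard views as leaves. The prover's bits are decision levels. The verifier's bits and the final coins are chance levels. Provers are then the same objects as policies. Write $\mathrm{acc}(P)$ for the probability that the true verifier accepts $P$.

The chance moves of a model need not resemble those of the true verifier. We correct for this by putting a likelihood ratio into the reward. This also avoids any sampling of the verifier's private state.

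**Proposition 2.** *Fix an input of length $n$, a number $\delta=1/\mathrm{poly}(n)$ below $1/2$, and any model $Q$ with probabilities of polynomial bit length. There are a prover $\hat P$ and a randomized test $\varphi$ with values in $\{0,1\}$, both running in time $n^{O(\log^2n)}$ with oracle access to $Q$, such that $\mathbb E_Q\varphi\le3\delta$ and, for every prover $P$,*

$$\mathrm{acc}(P)\le\mathrm{acc}(\hat P)+\mathbb E\,\varphi(\text{view with }P)+2\delta.\tag{4}$$

Thus any advantage that a prover has over $\hat P$ is detected by a single test against $Q$.

### 4.2 Modelling the simulator

We use two classical reductions. Both are black-box, so they apply separately to each auxiliary input $z$. All function families below are computable in time polynomial in $|z|$.

**Fact 1** (Yao [21], Impagliazzo and Luby [13]). For every family $F_z$ and polynomial $p$ there is a family $f_z$ with the following property. From an oracle inverting $f_z$ with probability $1/t$, one obtains in time $\mathrm{poly}(|z|,t)$ a sampler $I$ such that $(X,F_z(X))$ and $(I(F_z(X)),F_z(X))$ are within total variation $1/p(|z|)$, for uniform $X$.

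**Fact 2** (Håstad, Impagliazzo, Levin and Luby [10]). For every family $f_z$ there is a polynomial $\lambda$ such that, for every polynomial $\ell>\lambda$, there is a family $G_z:\{0,1\}^{\lambda(|z|)}\to\{0,1\}^{\ell(|z|)}$ with the following property. An oracle distinguishing the output of $G_z$ from uniform with advantage $1/2$ yields a polynomial-time inverter for $f_z$ with success probability $1/\mathrm{poly}(|z|)$.

**Lemma 3.** *Let $Y_z$ be a string sampled in polynomial time from $z$, with length depending only on $|z|$, and let $p$ be a polynomial. There is a family $f_z$ with the following property. If a circuit of size $t$ inverts $f_z$ with probability $1/t$ for all $z\in\{0,1\}^n$, then a circuit of size $\mathrm{poly}(n,t)$ computes models $Q_z$ of polynomial bit length such that, for all such $z$ and all $j\ge0$,*

$$\mathbb E\;TV\big(Q_z(\cdot\mid Y_{z,\le j}),\ \mathrm{Law}(Y_z\mid Y_{z,\le j})\big)\le1/p(n).$$

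The next lemma has a one-sided guarantee: members of the language are accepted even if the model is poor.

**Lemma 4.** *Let $L$ have a non-trivial argument, and put $\delta=\gamma/10$. Suppose that quasi-polynomial circuits compute models $Q_x$ of polynomial bit length, for all $x$ with length in an infinite set $\mathcal I$. Then for all large $n\in\mathcal I$, a quasi-polynomial circuit accepts every $x\in L$ of length $n$, and rejects every $x\notin L$ of length $n$ with $TV(Q_x,S(x))\le\delta$.*

*The conclusion also holds if condition 3 is replaced by the bound $TV(\text{honest view},S(x))\le\varepsilon_z+\delta$ for $x\in L$ of these lengths.*

### 4.3 One-way functions

Applying Lemma 4 twice, by the route of [12, 14], gives the main result.

**Theorem 2.** *Assume that NP contains a hard language. Then every language in NP has a non-trivial argument if and only if one-way functions exist.*

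The only superpolynomial overhead in the proof is that of Theorem 1. The theorem therefore also holds with "quasi-polynomial" replaced throughout by $n^{O(\log^2 n)}$.

For efficient provers we can weaken the zero-knowledge requirement to the usual one. A family $f_z$ is an *auxiliary-input one-way function* if, for every polynomial-size circuit family and polynomial $p$, every large length has a $z$ on which the inversion probability is below $1/p(|z|)$.

**Theorem 3.** *Let $L\in\mathrm{NP}$ be hard. Suppose that $L$ has a protocol satisfying (1) and conditions 1 and 2, whose prover runs in polynomial time given a witness. If condition 3 holds for polynomial-size distinguishers, then auxiliary-input one-way functions exist.*

Statistically sound proofs satisfy condition 2 automatically. For them, the hardness of $L$ is the only superpolynomial assumption.

## 5. Discussion

Against quasi-polynomial adversaries, neither many rounds nor private coins allow non-trivial zero knowledge for NP to avoid one-way functions, provided NP is hard. The proof rests on the fact that a constant-accuracy planner, applied to its own rescaled slack, converges geometrically.

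Two questions remain. The exponent of the planning problem lies between $\log\log n$ and $\log^2n$, and we do not know its order. The version of Theorem 2 with polynomial hardness and security is also open. Proposition 1 does not refute it, but shows that it cannot come from a faster algorithm for Theorem 1.

## Appendix A. Proofs

### A.1 Proofs for Section 3

**Proof of Lemma 1.** Each $K_j$ is constant along decision edges. At a chance node $u$, its factor $v_j(c)/\bar v_j(u)$ has $Q$-mean one. So $K_j$ is neutral with $K_j(s)=1$, which gives the first two claims of (a).

The function $u\mapsto\mathbb E_{\pi_j}[f\mid u]$ equals its $\pi_j$-average over the children. Accuracy therefore gives $|v_j(u)-\bar v_j(u)|\le2\xi$. Since $v_j\ge1$, we get $v_j(u)/\bar v_j(u)\ge e^{-2\xi}$.

Let $w$ be a leaf, so that $v_j(w)=f(w)$. Taking products over all edges $(u,c)$ between $s$ and $w$,

$$R(w)\prod_{j<T}K_j(w)=\prod_{j<T}\prod_{(u,c)}\frac{v_j(c)}{\bar v_j(u)}=\prod_{j<T}\Big(\frac{f(w)}{v_j(s)}\prod_{(u,c)}\frac{v_j(u)}{\bar v_j(u)}\Big)\ge\Big(\frac{f(w)e^{-2r\xi}}{\rho}\Big)^T.$$

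If $w$ is regular, then $R(w)^{1/T}\le D^{1/T}\le e^{0.05}$. Also $2r\xi=0.04$. The inequality of arithmetic and geometric means gives $H(w)\ge1.1\,e^{-0.09}f(w)\ge f(w)$.

Part (b) follows directly from accuracy.

For (c), note that $R$ is unchanged at chance nodes and that $\sum_cQ(c\mid u)R(c)=R(u)$ at decision nodes. This proves the claims about children. It also shows that $R$ is a nonnegative $Q$-martingale starting at one, so the maximal inequality gives the probability bound. ∎

**Proof of Lemma 2.** *The new supersolution.* Fix $s$. At a regular leaf $w$, Lemma 1(a) gives

$$U_s(w)\ge U(w)+A_s(w)-\min\{A_s(w),\theta\}\ge U(w)\ge0.\tag{5}$$

On regular nodes, $U_s$ agrees with a neutral function. By Lemma 1(c), its value at a regular internal node is either the value at a regular child or an average over regular children. Backward induction from (5) shows that $U_s\ge0$.

An irregular child of a regular node can only occur at a decision node, and $U_s$ vanishes on the whole subtree of that child. Hence $U_s$ is a supersolution below $s$.

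At any node $u$, the minimum defining $U'(u)$ is attained by a function that is a supersolution at $u$ and dominates $U'$ at the children of $u$. Thus $U'$ is a supersolution. On the leaves, $U'\le U\le g$.

By (5), $U'(w)\ne U(w)$ only if $w$ is irregular for one of its $r$ proper prefixes. Lemma 1(c) and a union bound over the length of that prefix give probability at most $r/D$.

*The new policies.* Fix $s$ and put $a=2-\rho_s\in[0,1]$. Since $s$ is regular and $\rho_s\le2$,

$$U'(s)\le U_s(s)=U(s)-\theta\big(2-\tfrac{11}{10}\rho_s\big)\le U(s)-\theta a+\theta/5.\tag{6}$$

Suppose first that $a<1/2$. Couple $\sigma'_s$ with a complete run of $\pi^*_s$ ending at a leaf $w$. A switch occurs exactly when $A_s(w)\ge\theta$, that is, when $f_s(w)=1$. Let $u^*$ be the switching node, or $w$ if there is no switch.

The function $U+A_s$ is constant at decision moves, and at chance nodes the decision to switch precedes the move. Hence $\mathbb E[U(u^*)+A_s(u^*)]=U(s)$. By (2), and because $g\ge U$ on the leaves,

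$$\mathbb E_{\sigma'_s}[g\mid s]\ge U(s)-\mathbb E\big[A_s(u^*)+\theta\,\mathbb I\{\text{switch}\}\big].$$

Without a switch, the bracket equals $\theta(2-f_s(w))$. With a switch, it is at most $2\theta=2\theta(2-f_s(w))$. By Lemma 1(b), its expectation is at most $2\theta(a+\xi)$.

If $a\ge1/2$, we use (2) directly. In both cases

$$\mathbb E_{\sigma'_s}[g\mid s]\ge U(s)-\theta\min\{2a,1\}-2\theta\xi.$$

Subtracting this from (6),

$$U'(s)-\mathbb E_{\sigma_s'}[g\mid s]\le\theta\big(\min\{2a,1\}-a+\tfrac15+2\xi\big)\le\theta\big(\tfrac12+\tfrac15+\tfrac1{25}\big)\le\tfrac34\theta.\qquad∎$$

**Proof of Theorem 1.** Let $U^{(0)}$ equal $g$ on the leaves and one elsewhere. With all policies equal to $Q$, this pair is $1$-good. Apply Refine $J$ times, with $\theta=1,\frac34,(\frac34)^2,\dots$

There are at most $JT4^{r+1}$ estimates in total. Given all earlier iterations, each is an average of $m$ independent variables in $[1,2]$. By Hoeffding's inequality [15] and the choice of $m$, all runs are accurate with probability at least $1-\varepsilon$.

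Let $\hat\pi$ be the final policy at the root, and let $E=\{w:U^{(J)}(w)<g(w)\}$. If all runs are accurate, Lemma 2 gives $Q(E)\le Jr/D\le\varepsilon$. Since $U^{(J)}\ge0$, we have $g\,\mathbb I\{w\notin E\}\le U^{(J)}(w)$. Therefore every policy satisfies

$$\mathbb E_\pi[g\,\mathbb I\{w\notin E\}]\le U^{(J)}(\mathrm{root})\le\mathbb E_{\hat\pi}[g]+(3/4)^J,$$

which proves (3).

For the running time, order the functions in layers: first $U^{(0)}$, then $v_0,\dots,v_{T-1}$ of the first stage (for all $s$), then $U^{(1)}$, and so on. There are $O(JT)=O(\log^2n)$ layers.

At decision nodes, $\pi_j(c\mid u)$ is proportional to $Q(c\mid u)\prod_{i<j}v_i(c)$. The quantities $A_s$, $H_s$ and $R$ at a node involve only its path and the children of that path. So one value in a layer needs $\mathrm{poly}(n)$ oracle calls and values from earlier layers. It is a rational expression of polynomial size in those values. The number of calls and the bit length thus grow by a factor $\mathrm{poly}(n)$ per layer, for a total of $n^{O(\log^2n)}$.

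We draw the randomness of an estimate when it is first needed, and store the result. This has the same law as drawing all estimates in advance. Membership in $E$ needs one value of $U^{(J)}$. The policy $\hat\pi$ makes at most $r$ moves and $J$ switches, each needing polynomially many values. ∎

**Proof of Proposition 1.** *The instances.* A *block* is a tree of depth $2h$ with decision nodes at even depths and chance nodes at odd depths. An instance of order $0$ and type $b\in\{0,1\}$ is a leaf with reward $b$.

An instance of order $k$ and type $b$ begins with a block. Draw $i$ uniformly from $\{0,\dots,h-1\}$. The splitting depth is $2i$ if $b=1$, and $2i+1$ if $b=0$. Every node at that depth independently picks a uniform child. The bottom nodes below that child get type $1$, and those below the other child get type $0$. Attach to the bottom nodes independent instances of order $k-1$ with these types.

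By induction, the optimal value is $1$ for type $1$ and $1-2^{-k}$ for type $0$. An optimal policy needs to deviate from uniform play only at splitting nodes.

Add a root decision between an instance of uniformly random type and a subtree with constant reward $1-2^{-k-1}$. The wrong choice loses $2^{-k-1}$, and some optimal policy has leaf law at most $2^{k+1}Q$. Take $h=2^k$ and $n=1/\varepsilon=2^{2k+5}$, so that $r=2hk+1\le n$. The guarantee of Theorem 1 bounds the expected loss by $(2^{k+1}+2)\varepsilon\le2^{-k-3}$. So the first move identifies the type with probability at least $3/4$.

*One block.* Queries for the types of bottom nodes can be answered by the following procedure, which delays reading $b$. It first draws $i$.

- If the new query shares its ancestor at depth $2i+2$ with an earlier query, it repeats that answer.
- If the new query shares its ancestor at depth $2i$ with no earlier query, it returns a fresh fair bit.
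- Otherwise it reads $b$, and from then on samples from the correct conditional law.

The answers have the correct law for both types.

Let $q$ be the largest integer with $q^22^q\le h$. For any query algorithm, let $X$ count the queries up to and including the one that causes the read, or all queries if there is none.

Fix the algorithm's coins. Its first $q$ queries form one of at most $2^q$ sequences. In each sequence, the last common ancestors of distinct queries lie at no more than $q$ depths. A read during these queries requires $2i$ or $2i+1$ to be one of those depths. Averaging over the coins,

$$\mathbb P(\text{read})\le\mathbb P(X\ge1)\frac{q2^q}{h}+\mathbb P(X>q)\le\frac2q\,\mathbb EX.\tag{7}$$

*Composition.* We claim that instances of order $k$ have an answering procedure for reward queries such that every algorithm satisfies

$$\mathbb E[\text{queries up to the read}]\ge(q/2)^k\,\mathbb P(\text{read}).\tag{8}$$

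For $k=0$, read the type at the first query.

For $k\ge1$, run an independent procedure of order $k-1$ at each bottom node. When one of them reads its type, pass that request as a query to the block procedure. Stop counting when the block procedure reads $b$.

From the viewpoint of any one bottom procedure, the rest of the system is a randomized query algorithm until that procedure reads its type. Summing the induction hypothesis over bottom nodes shows that the expected number of reward queries is at least $(q/2)^{k-1}\mathbb EX$, where $X$ counts the queries to the block. From the viewpoint of the block procedure, everything else is again a query algorithm. Now (7) gives (8).

Until $b$ is read, the run is independent of $b$. Success probability $3/4$ therefore requires $\mathbb P(\text{read})\ge1/2$. For large $k$ we have $q\ge k/2$, so at least $\frac12(k/4)^k=n^{\Omega(\log\log n)}$ queries are needed in expectation. ∎

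### A.2 Proofs for Section 4

**Proof of Proposition 2.** Call $w=(\tau,\omega)$ *consistent* if the verifier's bits in $\tau$ are those prescribed by $\omega$. Let $Q_V(w)$ be the product of the model's probabilities over the chance edges of $w$, including the bits of $\omega$. Put

$$W(w)=\frac{2^{-\kappa}\,\mathbb I\{w\text{ consistent}\}}{Q_V(w)}.$$

For a prover $P$, let $P(\tau)$ be the product of its conditional probabilities along $\tau$. The view $w$ has probability $P(\tau)2^{-\kappa}\mathbb I\{w\text{ consistent}\}$ against the true verifier, and probability $P(\tau)Q_V(w)$ in the model. So, for every prover, the true law has density $W$ with respect to the law in the model.

Taking the prover that follows $Q$ gives $\mathbb E_QW=1$, and hence $Q(W>1/\delta)\le\delta$.

Apply Theorem 1 with $\varepsilon=\delta^2$ and

$$g=\delta W\,\mathbb I\{w\text{ is accepting and }W\le1/\delta\}.$$

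Let $\hat P$ play $\hat\pi$, and let $\varphi=\mathbb I\{W>1/\delta\text{ or }w\in E\}$. When (3) holds, $\mathbb E_Q\varphi\le\delta+\delta^2$. Moreover, for every prover $P$, the true probability of acceptance with $\varphi=0$ equals

$$\delta^{-1}\mathbb E_P[g\,\mathbb I\{w\notin E\}]\le\delta^{-1}\mathbb E_{\hat\pi}[g]+\delta\le\mathrm{acc}(\hat P)+\delta,$$

where the expectations are taken in the model.

Averaging over the construction adds at most $\delta^2$ to each bound. The averaged bounds involve $\hat P$ and $\varphi$ only separately, so each may draw its own randomness. ∎

**Proof of Lemma 3.** Pad the length $r$ of $Y_z$ to a power of two. Apply Fact 1, with error $1/(2pr)$, to the map sending a uniform index $i$ and the sampler's coins to $(i,Y_{z,<i})$.

Given a prefix $u$, obtain coins from the inverter, run the sampler on them, and read the next bit. Let $q_z(u)$ be the probability of reading $1$. Then

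$$\sum_{i=1}^r\mathbb E\big|q_z(Y_{z,<i})-\mathbb P(Y_{z,i}=1\mid Y_{z,<i})\big|\le\frac1{2p}.$$

Polynomially many trials estimate $q_z(u)$ within $1/(8pr)$, with failure probability small enough for a union bound over all $(z,u)$. Fix coins for which all estimates succeed. Clip the estimates to $[1/(8pr),1-1/(8pr)]$ to define $Q_z$.

With $Q_z$ in place of $q_z$, the sum above is at most $1/p$. Coupling the remaining bits one at a time bounds each expected conditional distance by this sum. ∎

**Proof of Lemma 4.** Apply Proposition 2 to $Q_x$. The resulting $\hat P$ and $\varphi$ are quasi-polynomial circuit families, defined trivially outside $\mathcal I$. Put

$$\beta(x)=\mathrm{acc}(\hat P)+\mathbb E\,\varphi(S(x)).$$

Let $x\in L$. Under either version of the hypothesis, the means of $\varphi$ on the honest view and on $S(x)$ differ by at most $\varepsilon_z+\delta$. Applying (4) to the honest prover,

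$$\beta(x)\ge1-\varepsilon_c-\varepsilon_z-3\delta\ge\varepsilon_s+7\delta.$$

Let $x\notin L$ with $TV(Q_x,S(x))\le\delta$. Soundness and $\mathbb E_{Q_x}\varphi\le3\delta$ give $\beta(x)\le\varepsilon_s+4\delta$.

Estimate $\beta(x)$ within $\delta/2$ by independent runs, with failure probability below $2^{-n}$. Accept if the estimate exceeds $\varepsilon_s+6\delta$. By a union bound, some fixed choice of coins works for all $x$ of length $n$. ∎

**Proof of Theorem 2.** If one-way functions exist, the constructions of [10, 16, 9] give zero-knowledge proofs for NP with negligible errors. Their reductions have polynomial overhead, so they preserve quasi-polynomial security.

For the converse, suppose that every language in NP has a non-trivial argument and that no function is one-way. Let $L\in\mathrm{NP}$, with simulator $S$ and gap $\gamma$. We show that $L$ is not hard.

Apply Lemma 3 to $Y_x=S(x)$ with accuracy $\gamma/10$, obtaining a family $f_x$. Apply Fact 2 to this family with $\ell(n)=n+\lambda(n)+2$, taking $\lambda$ nondecreasing. Let $L'$ be the set of all outputs of all the generators $G_x$. Then $L'\in\mathrm{NP}$, and $L'$ contains at most a quarter of the strings of length $\ell(n)$.

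Let $S'$ and $\gamma'$ be the simulator and gap of an argument for $L'$. Apply Lemma 3, with auxiliary input used only through its length $n$ and with accuracy $\gamma'/40$, to the pair $(y,S'(y))$ for uniform $y\in\{0,1\}^{\ell(n)}$. By the usual padding of input lengths, the resulting family is a single polynomial-time function. It is not one-way. So for infinitely many $n$ we obtain a quasi-polynomial circuit computing a model of this pair.

Let $Q_y$ be the part of this model below the prefix $y$. By Lemma 3 with $j=\ell(n)$ and Markov's inequality, $TV(Q_y,S'(y))\le\gamma'/10$ for at least three quarters of all $y$. Lemma 4 then gives a quasi-polynomial circuit that accepts all members of $L'$ of length $\ell(n)$ and rejects at least half of all strings of that length.

This circuit distinguishes $G_x$ from uniform with advantage at least $1/2$, for every $x\in\{0,1\}^n$. Fact 2 gives an inverter for all these $f_x$. Lemma 3 gives quasi-polynomial models with $TV(Q_x,S(x))\le\gamma/10$ for all these $x$. A second use of Lemma 4 decides $L$ on infinitely many lengths. Since $L$ was arbitrary, this contradicts the assumption that NP contains a hard language. ∎

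**Proof of Theorem 3.** Suppose that no auxiliary-input one-way function exists, and put $\delta=\gamma/10$. Consider a sampler whose auxiliary input contains $x$, a candidate witness and a mode bit, suitably padded.

- In the first mode it outputs $S(x)$.
- In the second mode it draws a fair label $b$ and outputs $(w,b)$. Here $w$ is an honest view if $b=1$, and a sample of $S(x)$ if $b=0$.

Apply Lemma 3 with accuracy $\delta/4$. For infinitely many $n$ we obtain polynomial-size models for both modes, for all $x$ of length $n$ and all candidate witnesses.

Fix $x\in L$ and a witness. Let $d$ be the total variation distance between the honest view and $S(x)$, and let $\eta(w)=\mathbb P(b=1\mid w)$. The second model supplies an estimate $\hat\eta$ with $\mathbb E|\hat\eta-\eta|\le\delta/4$.

The Bayes classifier for $b$ has error $(1-d)/2$; see, e.g., [6, 11]. The classifier $\mathbb I\{\hat\eta>1/2\}$ exceeds this error by at most $2\mathbb E|\hat\eta-\eta|$ [6, Theorem 2.2]. Its distinguishing advantage is one minus twice its error, and hence at least $d-\delta$.

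This classifier has polynomial size. Hardwiring at each length the input and witness that maximize $d$, condition 3 gives $d\le\varepsilon_z+\delta$ for all large lengths in our infinite set.

The last statement of Lemma 4, applied with the models from the first mode, now decides $L$ on these lengths with quasi-polynomial circuits. This contradicts the hardness of $L$. ∎
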